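\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\kp}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\gtr}{\gtrsim}
\DeclareMathOperator{\dv}{div}

\title{Vacuum formation in compressible Euler equations in $\mathbb{R}^d$, $d\geq 5$}
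\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that vacuum can form in finite time in the compressible Euler equations with the ideal gas law, from $C^\infty$ initial data with positive density that are constant outside a ball. The result holds in every dimension $d\geq5$ for $\gamma>\gamma_d$, where $\gamma_d$ is explicit and tends to $1$ as $d\to\infty$. The vacuum appears at one point, at the time of the first singularity. This singularity is neither a shock nor an implosion: the velocity and the sound speed stay bounded in $C^\theta$ for every $\theta<1$. We construct the solution by prescribing the density at the origin and solving the equations in the radial direction.
\end{abstract}

\maketitle

\section{Introduction}

We study the isentropic compressible Euler equations in $\R^d$,
\begin{equation}\label{eq:euler}
\pa_t\rho+\dv(\rho\uu)=0,\qquad
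\pa_t(\rho\uu)+\dv(\rho\uu\otimes\uu)+\nabla p=0,\qquad
p=\tfrac1\gamma\rho^\gamma,
\end{equation}
with density $\rho$, velocity $\uu$ and adiabatic exponent $\gamma>1$. The initial data are smooth, have positive density, and equal a constant state outside a ball.

Such data launch a unique smooth solution, which may break down in finite time \cite{Lax,Sideris}. Two classical mechanisms of breakdown are now well understood. In a shock, the solution stays bounded while its gradient blows up \cite{CM,LS,BSV}. In an implosion, the density and the velocity become infinite \cite{MRRS1,MRRS2,BCG,CGSS}. Chen, Cialdea, Shkoller and Vicol \cite{CCSV} showed that an implosion in $\R^2$ can be accompanied by vorticity blowup, and Chen \cite{Chen} extended this to $\R^d$ for all $d\geq3$.

These works belong to the effort to list all possible first singularities. The authors of \cite{CCSV} ask whether the list is complete, and they single out the following open problem: \emph{in several space dimensions, can smooth, localized, non-vacuous data develop a vacuum at the time of the first singularity?} In one dimension the answer is no, since the density of a classical solution has a lower bound of order $(1+t)^{-1}$ \cite{GChen}.

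In this paper we show that the answer is yes in high dimensions. There are two difficulties. Firstly, we have no smooth self-similar profile with vanishing density to perturb, so the method of \cite{MRRS2,CCSV,Chen} is not available. Secondly, a singularity at the origin tends to leave a trace on its backward sound cone, and this trace makes the initial data only finitely differentiable. We remove it by letting the gas collapse and expand infinitely many times, on shrinking scales, before the vacuum appears.

\subsection{Radial symmetry in $\R^d$}

Throughout the paper we write
\[
\al=\frac{\gamma-1}{2},\qquad c=\rho^\al,\qquad n=d-1,\qquad \nu=\sqrt d,\qquad R=|x|,
\]
so that $c$ is the sound speed. For $\rho=\rho(R,t)>0$ and $\uu=u(R,t)\,x/R$, the system \eqref{eq:euler} reads
\begin{equation}\label{eq:radial}
\pa_t\rho+R^{-n}\pa_R(R^n\rho u)=0,\qquad \pa_tu+\pa_R\cB=0,\qquad \cB=\frac{c^2}{2\al}+\frac{u^2}{2}.
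\end{equation}
It is invariant under time reversal $(c,u)(R,t)\mapsto(c,-u)(R,-t)$ and under the scalings
\begin{equation}\label{eq:scaling}
(c,u)(R,t)\mapsto\frac{\theta}{\mu}\,(c,u)(\mu R,t_0+\theta t),\qquad \mu,\theta>0.
\end{equation}

\subsection{The main result}

Our standing assumption is
\begin{equation}\label{eq:range}
d\geq5,\qquad \gamma>\gamma_d:=\frac{d+2\sqrt d+2}{d-2\sqrt d}.
\end{equation}
The second condition is equivalent to $\al(\nu-2)>2+1/\nu$.

\begin{theorem}[\bf Vacuum formation]\label{thm:main}
Assume \eqref{eq:range}. There exist $T>0$, radially symmetric data with $\rho_0>0$ and $\rho_0-1,\ \uu_0\in C_c^\infty(\R^d)$, and a continuous pair $(\rho,\uu)$ on $\R^d\times[0,2T]$ taking these data at $t=0$, with the following properties.
\begin{itemize}
\item[(a)] Away from the single point $(x,t)=(0,T)$, the pair $(\rho,\uu)$ is a $C^\infty$ solution of \eqref{eq:euler} and $\rho>0$.
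\item[(b)] We have $\rho(0,T)=0$. More precisely, for some $C>1$ and all $t\neq T$ close to $T$,
\begin{equation}\label{eq:rate}
\exp\big(-C\big|\log|T-t|\big|^{3/2}\big)\leq\rho(0,t)\leq\exp\big(-C^{-1}\big|\log|T-t|\big|^{3/2}\big).
\end{equation}
\item[(c)] For every $s<\frac d2+1$, the pair $(\uu,c-1)$ is bounded in $H^s(\R^d)$ uniformly in $t\in[0,2T]$. In particular it is bounded in $C^\theta(\R^d)$ for every $\theta<1$.
\end{itemize}
\end{theorem}

By uniqueness, $(\rho,\uu)$ is the classical solution of the Cauchy problem on $[0,T)$. Since $\pa_t\log\rho=-\dv\uu$ at $x=0$, we have $\int_0^t\dv\uu(0,t')\,dt'\to+\infty$ as $t\to T^-$. Hence $T$ is the time of the first singularity.

\begin{remark}[\bf A new type of singularity]
The density and the velocity are bounded, so this is not an implosion. A generic shock forms with a $C^{1/3}$ cusp \cite{BSV}, whereas our solution stays almost Lipschitz and is smooth again for $t>T$. The range of $s$ in (c) is sharp up to the endpoint, because a bound with $s>\frac d2+1$ would control $\nabla\uu$.
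\end{remark}

\begin{remark}[\bf The range of parameters]
Every $\gamma>1$ is covered once $d$ is large. For example, \eqref{eq:range} holds for $\gamma\geq22$ and $d\geq5$, for $\gamma=3$ and $d\geq18$, for $\gamma=\frac53$ and $d\geq70$, and for $\gamma=\frac75$ and $d\geq154$. We do not settle the problem for $d\leq4$, and in particular not in the physical dimensions. Our mechanism needs the inequality \eqref{eq:rstar} below, which forces $d\geq5$. We make no claim about stability.
\end{remark}

The proof rests on a large data existence result of independent interest: the density at the origin can be prescribed freely, and no shock ever forms.

\begin{theorem}[\bf Prescribed central density]\label{thm:central}
Assume \eqref{eq:range}. Let $\varrho\in C^\infty(\R)$ be positive and constant outside a compact interval. Then \eqref{eq:euler} has a radially symmetric $C^\infty$ solution on $\R^d\times\R$ with $\rho>0$, $|\uu|\leq c/(\al\sqrt d)$, and $\rho(0,t)=\varrho(t)$ for all $t$.
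\end{theorem}

\subsection{Recent results on singularity formation for Euler}

We mention only the works that are closest to ours.

\subsubsection{Shocks and implosions}
Multi-dimensional shock formation is treated in \cite{CM,LS,BSV}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} constructed smooth self-similar implosions; see \cite{BCG,CGSS} for further profiles and for non-radial perturbations. The vorticity blowup in \cite{CCSV,Chen} is built on these profiles. In 2026, Chen, Shkoller and Vicol \cite{CSV} found non-isentropic implosions whose pressure vanishes at the origin, and Cicortas, Rodnianski and Sandine \cite{CRS} proved that the known isentropic ones are unstable to shock formation. None of these solutions develops a vacuum.

\subsubsection{Vacuum}
The closest earlier result is due to Jenssen and Johnson \cite{JJ}. For $d=3$ and large $\gamma$, they combine analysis and numerics to obtain continuous self-similar flows whose density vanishes at the origin at one instant. These flows are unbounded at spatial infinity. They also cross the sonic line at a node, where the regularity is in general finite. Positive lower bounds for the density of radial supersonic expanding waves away from the origin are proved in \cite{CCW,CEHS}. Vacuum produced by discontinuous data is studied in \cite{JiaLuo}, and gradient blowup for data that already contain vacuum in \cite{JLM}.

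\subsubsection{Other related singularities}
For the incompressible Euler equations, blowup has been obtained for $C^{1,\theta}$ data \cite{Elgindi}, for smooth data in a domain with boundary \cite{ChenHou}, and recently for smooth data without boundary; see \cite{ABC} and the exposition \cite{Zheng}. These last constructions also involve infinitely many scales. They amplify layers of vorticity, while our flow is irrotational.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:setup} rewrites the equations with $R$ as the evolution variable and explains the ideas. Section~\ref{sec:global} solves this problem globally. Section~\ref{sec:higher} contains the higher order estimates and the proof of Theorem~\ref{thm:central}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:vacuum}.

\section{Setup in the radial variable and ideas of the proof}\label{sec:setup}

\subsection{The radius as the evolution variable}

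We consider subsonic flows, $|u|<c$, and set
\[
y=\log R,\qquad m=\frac{\al u}{c},\qquad W=c+\al u=c(1+m),\qquad Z=c-\al u=c(1-m),\qquad \lam_\pm=c\pm u.
\]
Then $\lam_+=aW+bZ$ and $\lam_-=aZ+bW$, where $a=\frac12+\frac1{2\al}$ and $b=\frac12-\frac1{2\al}$. The system \eqref{eq:radial} becomes
\begin{equation}\label{eq:WZ}
\lam_+D_+W=-nc^2m,\qquad \lam_-D_-Z=nc^2m,\qquad D_\pm=\pa_y\pm\frac{R}{\lam_\pm}\pa_t .
\end{equation}
This is a hyperbolic system with $y$ in the role of time. A \emph{characteristic} is an integral curve of $D_+$ or $D_-$. We parametrize it by $y$ and measure its \emph{length} in $y$.

For $|m|<1$ we introduce
\begin{equation}\label{eq:kappa}
f=\frac Rc,\qquad \kp_+=1-\frac{\pa_yW}{W},\qquad \kp_-=1-\frac{\pa_yZ}{Z},\qquad E=1-dm^2 .
\end{equation}
The function $f$ is the local acoustic time scale. The quantities $m,\kp_\pm,E$ and the fields $D_\pm$ are invariant under \eqref{eq:scaling}. They satisfy a closed system, which we derive in Appendix~\ref{app:identities}.

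\begin{lemma}\label{lem:system}
For a smooth subsonic solution of \eqref{eq:WZ} with $|m|<1$,
\begin{align}
\big(1\pm\tfrac m\al\big)D_\pm m&=\pm\big((1-m^2)\kp_\mp-E\big),\label{eq:m}\\
\big(1\pm\tfrac m\al\big)D_\pm\kp_\pm&=-G(\pm m,\kp_\pm)\,\kp_\pm+H(\pm m,\kp_\pm)\,\kp_\mp,\label{eq:k}
\end{align}
where
\[
G(m,\kp)=\frac{n(1+m^2)}{2(1+m)}+a(1+m)(1-\kp),\qquad
H(m,\kp)=\frac{n(1-m)^2}{2(1+m)}-b(1-m)(1-\kp).
\]
\end{lemma}

\subsection{The affine profile}

For $t\neq0$, the system \eqref{eq:radial} has the explicit solution
\begin{equation}\label{eq:affine}
u=\frac{R}{(1+\al d)\,t},\qquad c=\frac{R}{\bar f\,|t|},\qquad \bar f=\frac{1+\al d}{\al\nu}.
\end{equation}
It is a collapse for $t<0$ and an expansion for $t>0$, and it satisfies $\kp_+=\kp_-=E=0$. It belongs to the classical family of affine flows (see e.g.\ \cite{Kidder}) and corresponds to the point $P_5$ in the phase portrait of \cite{MRRS1}. Its fast characteristics are $|t|=CR^{r_*}$, and \eqref{eq:range} gives
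\begin{equation}\label{eq:rstar}
r_*=\frac{\bar f}{1+\frac1{\al\nu}}=\frac{1+\al d}{1+\al\nu}>2 .
\end{equation}
Note that $r_*<\sqrt d$ for all $\al>0$.

\subsection{Key observations and ideas of the proof}

This subsection is informal. We place the singular time at $t=0$.

\medskip
\noindent\textbf{(a) Solving outward from the axis.}
We prescribe $c_0(t)=c(0,t)$ and solve \eqref{eq:WZ} for increasing $R$. For large $d$ and small Mach number, $c^2$ approximately solves the logarithmic diffusion equation $\frac nR\pa_Rc^2=\pa_t^2\log c^2$, which has no shocks. We find an exact counterpart of this fact: the system \eqref{eq:m}--\eqref{eq:k} has a compact invariant region. Vacuum is then easy to produce, by letting $c_0(t)\to0$ as $t\to0$. The whole difficulty is to make the solution smooth on an earlier time slice.

\medskip
\noindent\textbf{(b) The affine profile damps all derivatives.}
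Along a characteristic, scale invariant derivatives of order $k+1$ grow at a rate of at most
\[
-g+C_k(\kp_++\kp_-+E),\qquad g>0 .
\]
In general this controls only finitely many derivatives. To control all of them, every characteristic should spend almost all of its length in regions where the flow is close to \eqref{eq:affine}.

\medskip
\noindent\textbf{(c) Infinitely many bounces.}
One affine phase is not enough. Along an incoming characteristic, the collapse sends $c$ to infinity, while the expansion sends $c$ to zero only in infinite time. We therefore alternate the two phases. We take $c_0$ to be a train of narrow spikes at times $\pm2^{-j}$, with heights tending to zero. Each spike is a bounce that turns a collapse into an expansion. Since $\int\cB\,dt$ is almost conserved in $R$, a bounce lasts for a time proportional to $R^2$. By \eqref{eq:rstar} the characteristics outrun it, and they cross it in bounded length. The affine phases become longer and longer as $j\to\infty$, which yields $C^\infty$ smoothness.

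\subsection{Comparison with existing works}

The proofs in \cite{MRRS2,CGSS,CCSV,Chen} perturb a self-similar profile and evolve it forward in time. We use no stability analysis of this kind. The competition in (b) between damping and the separation of characteristics is the one that sets the regularity threshold at the sonic point in \cite{MRRS1,CRS}.

Several tools are adapted from other contexts. Exchanging the roles of time and space is a standard device in the boundary control of one-dimensional hyperbolic systems \cite{LiRao}. Invariant regions for gradient variables were used for the forward Euler evolution in \cite{GChen,CCW,CEHS}. The inequality $\kp_\pm\geq0$ is an analogue of the Aronson--B\'enilan estimate \cite{AB}, and the proof of Lemma~\ref{lem:harnack} follows the local mass estimate of Herrero and Pierre \cite{HP} for fast diffusion.

\subsection{Notation}

We write $A\les B$ if $A\leq CB$, and $A\asymp B$ if $A\les B\les A$. Constants may depend on $d$, $\gamma$ and the number of derivatives. Other dependence is shown by a subscript or stated in words. Constants never depend on the approximation parameters $\e$ and $N$ below.

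We use only the following classical theory \cite{Kato,Majda,Hormander}. A quasilinear symmetric hyperbolic system, with smooth data that are constant outside a compact set, has a unique local smooth solution. The solution has finite propagation speed, and its lifespan is bounded below in terms of a high Sobolev norm of the data and their distance to the boundary of the state space. It continues as long as it stays in a compact subset of the state space with bounded first derivatives.

\section{Global existence in the radial direction}\label{sec:global}

To avoid the singular axis, we start from a small radius $\e>0$:
\begin{equation}\label{eq:data}
c(\e,t)=c_0(t),\qquad u(\e,t)=0 .
\end{equation}
We always assume that
\begin{equation}\label{eq:adm}
c_0\in C^\infty(\R)\ \text{is positive and constant outside a compact interval},\qquad \e|c_0'|\leq\tfrac12c_0^2 .
\end{equation}

\subsection{An invariant region}

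Define
\[
h(m)=\frac{\nu(1+\nu m)}{1+m},\qquad
\Omega=\big\{(m,\kp_+,\kp_-):\ |m|<1,\ \ 0\leq\kp_+\leq h(m),\ \ 0\leq\kp_-\leq h(-m)\big\}.
\]
In $\Omega$ we have $h(\pm m)\geq0$. Thus $\Omega$ is compact, and in it
\begin{equation}\label{eq:mach}
|m|\leq\frac1\nu,\qquad 0\leq E\leq1,\qquad \frac{|u|}{c}\leq\frac1{\al\nu}<\frac12 .
\end{equation}

\begin{lemma}\label{lem:algebra}
There is $g_0>0$ such that for $|m|\leq1/\nu$, $h=h(m)$ and $0\leq\kp\leq h$,
\[
H(m,\kp)\geq0,\qquad G(m,\kp)\geq g_0,\qquad (1-m^2)h'\geq H(m,h),\qquad G(m,h)\,h\geq h'E .
\]
\end{lemma}

\begin{proof}
Let $\xi=1+(\nu+1)m$. By \eqref{eq:range}, $|\xi|/\al\leq(2+1/\nu)/\al<\nu-2$. We have $n=(\nu-1)(\nu+1)$ and
\[
h-1=\frac{(\nu-1)\xi}{1+m},\qquad h'=\frac{\nu(\nu-1)}{(1+m)^2},\qquad h'E=h\,\frac{(\nu-1)(1-\nu m)}{1+m}.
\]
Using $(\nu+1)(1-m)=\nu+2-\xi$ and $2b=1-1/\al$, we get
\begin{align*}
H(m,h)&=\frac{(\nu-1)(1-m)}{2(1+m)}\Big(\nu+2-\frac\xi\al\Big),\\
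(1-m^2)h'-H(m,h)&=\frac{(\nu-1)(1-m)}{2(1+m)}\Big(\nu-2+\frac\xi\al\Big).
\end{align*}
Using $(\nu+1)(1+m^2)-2(1-\nu m)=(1+m)(\xi+\nu-2)$ and $2a=1+1/\al$, we get
\[
G(m,h)-\frac{(\nu-1)(1-\nu m)}{1+m}=\frac{\nu-1}{2}\Big(\nu-2-\frac\xi\al\Big).
\]
The three right sides have positive lower bounds. This proves the last two claims. It also proves the second, since $G$ is decreasing in $\kp$. Finally, $H$ is affine in $\kp$, we have $H(m,h)\geq0$, and $H(m,0)\geq(1-m)\big(\frac12(\nu-1)^2-b\big)\geq0$.
\end{proof}

\begin{proposition}\label{prop:global}
Assume \eqref{eq:adm}. The problem \eqref{eq:WZ}, \eqref{eq:data} has a unique smooth solution on $\{R\geq\e,\ t\in\R\}$, with $c>0$ and $(m,\kp_+,\kp_-)\in\Omega$. Moreover, $W/R$ and $Z/R$ are nonincreasing in $R$, the function $f$ is nondecreasing in $R$, and
\begin{equation}\label{eq:lip}
|\pa_y(W,Z)|+f|\pa_t(W,Z)|\les c,\qquad |\pa_tf|\les1 .
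\end{equation}
\end{proposition}

\begin{proof}
At $R=\e$ we have $m=0$ and $\kp_\pm=1\pm\e c_0'/c_0^2\in[\frac12,\frac32]$. Since $h(0)=\nu>2$, the four functions $\kp_\pm$ and $h(\pm m)-\kp_\pm$ are at least $\frac12$ there.

Consider an interval of $y$ on which the solution exists and stays in $\Omega$. By \eqref{eq:k} and $H\geq0$, we have $D_+\kp_+\geq-C\kp_+$. By \eqref{eq:m} and \eqref{eq:k},
\[
\big(1+\tfrac m\al\big)D_+\big(h(m)-\kp_+\big)=\big[(1-m^2)h'-H(m,\kp_+)\big]\kp_-+G(m,\kp_+)\kp_+-h'E .
\]
Replacing $\kp_+$ by $h(m)$ on the right side changes it by $O(h(m)-\kp_+)$. After this replacement it is nonnegative, by Lemma~\ref{lem:algebra}. Hence $D_+(h(m)-\kp_+)\geq-C(h(m)-\kp_+)$. The same holds along $D_-$ with $-m,\kp_-$ in place of $m,\kp_+$. Therefore all four functions are at least $\frac12(\e/R)^C$.

On this interval, \eqref{eq:lip} follows from the boundedness of $\kp_\pm$ and from \eqref{eq:WZ}. In particular, $c$ stays between two positive constants for bounded $y$. With \eqref{eq:mach}, this shows that the solution stays in a compact subset of $\{\lam_\pm>0\}$ with bounded first derivatives. It is also constant for large $|t|$. So it continues beyond any finite value of $y$, and it remains in the interior of $\Omega$. The monotonicity statements follow from $\kp_\pm\geq0$ and $2c=W+Z$.
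\end{proof}

\subsection{Estimates of the sound speed}

The size of $f$ is determined by the local mass of the data,
\[
\mm(t,\theta)=\int_{t-\theta}^{t+\theta}c_0(t')^2\,dt' .
\]

\begin{lemma}\label{lem:harnack}
There is $C_*=C_*(d,\gamma)$ such that for all $R\geq\e$, $t\in\R$ and $\theta>0$:
\begin{itemize}
\item[(a)] $f(R,t)\gtr\min\{\theta,\ R^2/\mm(t,\theta)\}$;
\item[(b)] if $\theta\,\mm(t,\theta)\geq C_*R^2$, then $f(R,t)\les\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:mach}, $\cB\asymp c^2$. Let $\psi$ be a cutoff function in time with $\|\psi'\|_{L^2}\les\theta^{-1/2}$, and let $I(R)=\int\cB\psi^2\,dt'$. By \eqref{eq:radial}, $|I'|=2|\int u\psi\psi'\,dt'|\les\theta^{-1/2}I^{1/2}$. Hence
\begin{equation}\label{eq:mass}
\big|I(R)^{1/2}-I(\e)^{1/2}\big|\les R\,\theta^{-1/2}.
\end{equation}

For (a), take $\psi=1$ on $|t'-t|\leq\theta/2$, supported in $|t'-t|\leq\theta$. We may assume $f(R,t)<\theta$. By \eqref{eq:lip}, $f(R,t')\les f(R,t)$ for $|t'-t|\leq f(R,t)/2$. Thus
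\[
\frac{R^2}{f(R,t)}\les I(R)\les\mm(t,\theta)+\frac{R^2}{\theta}.
\]

For (b), take $\psi=1$ on $|t'-t|\leq\theta$, supported in $|t'-t|\leq2\theta$. If $C_*$ is large, \eqref{eq:mass} gives $I(R)\geq R^2/\theta$. So $f(R,t')\les\theta$ for some $t'$ with $|t'-t|\leq2\theta$, and \eqref{eq:lip} gives the claim.
\end{proof}

\section{Higher order estimates}\label{sec:higher}

\subsection{Estimates near the axis}

\begin{lemma}\label{lem:axis}
Suppose that for some $t_0\in\R$ and $\tau,L>0$,
\begin{equation}\label{eq:scales}
c_0\asymp L/\tau,\qquad |\pa_t^kc_0|\les L\tau^{-1-k}\quad(k\geq1),\qquad\text{for }|t-t_0|\leq\tau/2 .
\end{equation}
There is $\delta_0\in(0,1)$ such that for $t=t_0$, $\e\leq R\leq\delta_0L$, and all $k\geq0$, $i\geq1$,
\begin{equation}\label{eq:axis}
c\asymp L/\tau,\qquad |\pa_t^kc|\les L\tau^{-1-k},\qquad |\pa_t^ku|+|\pa_y^i\pa_t^k(c,u)|\les R\,\tau^{-1-k}.
\end{equation}
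Here $\delta_0$ and the constants depend only on $d,\gamma$ and the constants in \eqref{eq:scales}.
\end{lemma}

\begin{proof}
By \eqref{eq:scaling} we may take $t_0=0$ and $\tau=L=1$. Let $\cJ=\rho u$ and $V=(\cB,\cJ)$. The map $(u,\rho)\mapsto V$ is locally invertible in the subsonic region, and \eqref{eq:radial} reads
\begin{equation}\label{eq:V}
\pa_RV+\mathbf A\,\pa_tV=-\frac nR\,(0,\cJ),\qquad \mathbf A=\frac{\pa(u,\rho)}{\pa(\cB,\cJ)} .
\end{equation}
The matrix $\mathbf A$ has left eigenvectors $(1,\pm c/\rho)$ with eigenvalues $\pm1/\lam_\pm$.

We work in the trapezoid $\{\e\leq R\leq\delta_0,\ |t|\leq\frac12-C_1R\}$, under the bootstrap assumption that $c$ lies between half the infimum and twice the supremum of $c_0$ on $[-\frac12,\frac12]$. We fix $C_1$ so that $1/\lam_\pm\leq C_1$, and require $C_1\delta_0\leq\frac14$. Then characteristics traced toward $R=\e$ stay in the trapezoid. Set
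\[
P_k^\pm=\pa_t^k\cB\pm\frac c\rho\,\pa_t^k\cJ ,
\]
and let $\cN_k(R)$ be the supremum of $|P_k^+|$ and $|P_k^-|$ over the part of the trapezoid with radius at most $R$. Since $R^n\cJ=-\int_\e^R(R')^n\pa_t\rho\,dR'$, we have $|\cJ|\les R\cN_1$, and so $|\pa_RV|\les\cN_1$. Differentiating \eqref{eq:V}, we obtain
\[
\big(\pa_R\pm\lam_\pm^{-1}\pa_t\big)P_k^\pm=-\frac n{2R}\big(P_k^\pm-P_k^\mp\big)+\mathcal R_k^\pm .
\]
Here $|\mathcal R_1^\pm|\les\cN_1^2$. For $k\geq2$ we have $|\mathcal R_k^\pm|\les1+\cN_k$, once $\cN_1,\dots,\cN_{k-1}$ are bounded.

At a point where $|P_k^\pm|\geq|P_k^\mp|$, the singular term does not increase $|P_k^\pm|$. The maximum principle therefore gives
\[
\cN_k(R)\leq\cN_k(\e)+\int_\e^R\sup|\mathcal R_k^\pm|\,dR' .
\]
For $\delta_0$ small, the case $k=1$ yields $\cN_1\les1$ and $|c-c_0|\les\delta_0$, which closes the bootstrap. Gr\"onwall's inequality then gives $\cN_k\les1$ for all $k$, with the same $\delta_0$. The formula for $\cJ$ gives $|\pa_t^k\cJ|\les R$. Finally, $\pa_yV=-R\mathbf A\pa_tV-n(0,\cJ)$, so $|\pa_y^i\pa_t^kV|\les R$ by induction on $i\geq1$.
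\end{proof}

\subsection{Estimates along characteristics}

We measure higher regularity by the transversal derivatives
\[
Y_k^+=D_-^k\kp_+,\qquad Y_k^-=D_+^k\kp_-,\qquad k\geq1 .
\]
They are invariant under \eqref{eq:scaling}. In particular, they are bounded at every point where \eqref{eq:axis} holds.

\begin{proposition}\label{prop:higher}
Let $R_1>\e$, and let $\cU$ be a closed set that contains $\{R=\e\}$ and on which every $Y_k^\pm$ is bounded. Suppose that for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:average}
\int E\,dy\leq C_\eta+\eta\Lambda
\end{equation}
along every characteristic segment of length $\Lambda$ in $\{R\leq R_1\}\setminus\cU$. Then
\begin{equation}\label{eq:allder}
|\pa_y^i(f\pa_t)^k(c,u)|\leq C_{i,k}\,c\qquad\text{for }\e\leq R\leq R_1\text{ and all }i,k\geq0 .
\end{equation}
The constants depend only on $d,\gamma$, the constants $C_\eta$ and the bounds on $\cU$.
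\end{proposition}

\begin{proof}
\textbf{Step 1. The commutator.}
Let $f_\pm=R/\lam_\pm$. A direct computation gives
\[
[D_+,D_-]=\Gamma\,(D_--D_+),\qquad \Gamma=\pa_y\log(f_++f_-)+\frac f2\,\pa_t\log\frac{\al+m}{\al-m}.
\]
We have
\[
\pa_y\log f_+=\frac{aW\kp_++bZ\kp_-}{\lam_+},\qquad
\pa_y\log f_-=\frac{aZ\kp_-+bW\kp_+}{\lam_-},\qquad
f\pa_t=\frac12\Big(1-\frac{m^2}{\al^2}\Big)(D_+-D_-).
\]
By \eqref{eq:m}, $\Gamma$ is therefore a smooth function of $(m,\kp_+,\kp_-)$, and $|\Gamma|\les\kp_++\kp_-+E$.

\medskip
\textbf{Step 2. The equation for $Y_k^\pm$.}
Write \eqref{eq:k} as $D_\pm\kp_\pm=F_\pm(m,\kp_+,\kp_-)$. Let $\cA_k$ be the set of polynomials in $Y_i^\pm$, $1\leq i\leq k$, whose coefficients are smooth functions of $(m,\kp_+,\kp_-)\in\Omega$. We claim that for $k\geq1$,
\begin{equation}\label{eq:Yk}
D_\pm Y_k^\pm-\big(\pa_{\kp_\pm}F_\pm+k\Gamma\big)Y_k^\pm\in\cA_{k-1}.
\end{equation}
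For $k=1$ we have $D_+Y_1^+=D_-F_++\Gamma(Y_1^+-F_+)$. Since $D_-m$ and $D_-\kp_-$ lie in $\cA_0$, this is \eqref{eq:Yk}. Suppose that \eqref{eq:Yk} holds up to order $k$, for both signs. Then $D_\pm\cA_{k-1}\subset\cA_k$ and $D_\pm Y_k^\pm\in\cA_k$. The identity
\[
D_+Y_{k+1}^+=D_-D_+Y_k^++\Gamma\big(Y_{k+1}^+-D_+Y_k^+\big)
\]
now gives \eqref{eq:Yk} at order $k+1$. The other sign is symmetric.

\medskip
\textbf{Step 3. Damping.}
By $G\geq g_0$ and Step 1, there is $g=g(d,\gamma)>0$ such that
\[
\pa_{\kp_\pm}F_\pm+k\Gamma\leq-g+C_k(\kp_++\kp_-+E).
\]
By \eqref{eq:m}, \eqref{eq:k} and \eqref{eq:mach},
\[
D_+m\geq\tfrac12\kp_--2E,\qquad D_+\kp_+\leq-\tfrac23g_0\kp_++C\kp_- .
\]
Since $m$ and $\kp_+$ are bounded, it follows that
\[
\int(\kp_++\kp_-)\,dy\les1+\int E\,dy
\]
along any segment of a $D_+$ characteristic. The same holds for $D_-$. We now use \eqref{eq:average} with $\eta$ small depending on $k$. On each segment of length $\Lambda$ in $\{R\leq R_1\}\setminus\cU$, we obtain
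\begin{equation}\label{eq:damp}
\int\big(\pa_{\kp_\pm}F_\pm+k\Gamma\big)\,dy\leq C_k-\tfrac12g\Lambda .
\end{equation}

Suppose that the $Y_i^\pm$ with $i<k$ are bounded for $R\leq R_1$. From any point, follow the $D_\pm$ characteristic toward smaller $R$ until it first meets $\cU$. Duhamel's formula for \eqref{eq:Yk} and the bound \eqref{eq:damp} show that $Y_k^\pm$ is bounded. By induction, every element of every $\cA_k$ is bounded for $R\leq R_1$. Finally, $\pa_y$ and $f\pa_t$ are combinations of $D_\pm$ with coefficients in $\cA_0$, and $D_\pm\log c\in\cA_0$. This proves \eqref{eq:allder}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:central}}

We need one more lemma, which is proved in Appendix~\ref{app:axis}.

\begin{lemma}\label{lem:smooth}
Let $(c,u)$ be a smooth solution of \eqref{eq:radial} on $(0,R_0)\times I$, where $I$ is an open interval. Suppose that $c\asymp1$, $|u|\leq c/2$, and that $\pa_t^kc$ and $\pa_R\pa_t^kc$ are bounded for every $k\geq0$. Then $(\rho,u\,x/R)$ extends to a $C^\infty$ solution of \eqref{eq:euler} on $\{|x|<R_0\}\times I$.
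\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:central}]
Let $c_0=\varrho^\al$, and allow constants to depend on $c_0$. For small $\e$, Proposition~\ref{prop:global} gives a solution on $R\geq\e$. Lemma~\ref{lem:harnack} with $\theta\asymp R$ gives $c\asymp1$. Lemma~\ref{lem:axis} applies at every $t_0$ with $\tau=L=1$. Take $\cU=\{\e\leq R\leq\delta_0\}$. Then \eqref{eq:average} is trivial, because the segments have length at most $\log(R_1/\delta_0)$.

By Proposition~\ref{prop:higher}, a subsequence converges as $\e\to0$ in $C^\infty_{\rm loc}(\{R>0\})$. The limit satisfies \eqref{eq:mach}, \eqref{eq:axis} and $c(0^+,t)=c_0(t)$. By Lemma~\ref{lem:smooth} it is smooth across the axis.
\end{proof}

\section{Vacuum formation}\label{sec:vacuum}

In this section the vacuum forms at $t=0$. We first build approximate solutions with $2N$ bounces, where $N\geq2$. We then verify \eqref{eq:average} uniformly in $N$ and let $N\to\infty$.

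\subsection{Choice of the central data}

Let $t_j=2^{-j}$ and $w_j=4^{-j}$ for $j\geq1$. Define the even functions
\begin{equation}\label{eq:tau}
\begin{gathered}
\tau(t)=\min\Big\{1,\ \min_{1\leq j\leq N}\big(w_j+\big||t|-t_j\big|\big)\Big\},\\
S(t)=1+\int_{\min\{|t|,2\}}^2\frac{dt'}{\tau(t')},\qquad L(t)=\exp\big(-S(t)^{3/4}\big).
\end{gathered}
\end{equation}
On $\{|t|\geq t_N\}$ they agree with the functions obtained for $N=\infty$. The function $\tau$ is $1$-Lipschitz, $L$ is nondecreasing in $|t|$, and
\begin{equation}\label{eq:Lslow}
|(\log L)'|\leq S^{-1/4}/\tau .
\end{equation}
In particular, $\tau(t')\asymp\tau(t)$ and $L(t')\asymp L(t)$ for $|t'-t|\leq\tau(t)/2$.

Fix a smooth $\varphi\geq0$, supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. Set
\[
c_0(t)=\int_\R\varphi\Big(\frac{t-t'}{\tau(t')}\Big)\frac{L(t')}{\tau(t')^2}\,dt' .
\]
Then $c_0$ is smooth, it is constant for $|t|\geq3$, and it satisfies \eqref{eq:scales} at every $t_0$ with $\tau=\tau(t_0)$ and $L=L(t_0)$. The constants are uniform in $t_0$ and $N$. Let $\delta_0$ be given by Lemma~\ref{lem:axis}, and decrease it so that $\delta_0L|c_0'|\leq\frac12c_0^2$. We take $\e=\delta_0L(0)$, so that \eqref{eq:adm} holds. Let $(c,u)$ be the solution from Proposition~\ref{prop:global}, and put
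\[
\cU=\{(R,t):\ \e\leq R\leq\delta_0L(t)\}.
\]
By Lemma~\ref{lem:axis}, every $Y_k^\pm$ is bounded on $\cU$ uniformly in $N$.

We divide $[-\frac34,\frac34]$ into \emph{cells}. The cells of index $j<N$ are $\pm[\frac34t_j,\frac32t_j]$, and those of index $N$ are $\pm[0,\frac32t_N]$. The \emph{center} of a cell of index $j$ is $t_*=\pm t_j$. On such a cell,
\begin{equation}\label{eq:cell}
\tau(t)\asymp w_j+|t-t_*|,\qquad S(t)\asymp j^2,\qquad \log\frac1{L(t)}\asymp j^{3/2}.
\end{equation}
Indeed, the other centers are at distance at least $t_j/4$, and a cell of index $i$ contributes an amount comparable to $i$ to $S$. Using the functions with $N=\infty$, we define for all $j\geq1$
\[
L_j=L(t_j),\qquad M_j=\frac{L_j^2}{w_j},\qquad \beta_j(R)=w_j+\frac{R^2}{M_j}=w_j\Big(1+\frac{R^2}{L_j^2}\Big).
\]
Thus $M_j$ is the mass of the $j$-th spike and $\beta_j(R)$ is its width at radius $R$. Since $S(t_{j+1})-S(t_j)\asymp j$, we have $\log(L_j/L_{j+1})\asymp j^{1/2}$. Hence
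\begin{equation}\label{eq:gap}
M_{j+1}/M_j\to0\qquad\text{as }j\to\infty .
\end{equation}

\begin{lemma}\label{lem:f}
For $R\geq\e$ and $1\leq j\leq N$,
\begin{align}
f&\gtr\tau(t)&&\text{if }R\geq\delta_0L(t),\label{eq:F1}\\
f&\les\tau(t)\big(1+R^2/L(t)^2\big)&&\text{for all }t,\label{eq:F2}\\
f&\gtr\min\{t_j,\ R^2/M_j\}&&\text{if }|t|\leq\tfrac32t_j,\label{eq:F3}\\
f&\les\big||t|-t_j\big|+\beta_j(R)&&\text{for all }t.\label{eq:F4}
\end{align}
\end{lemma}

\begin{proof}
We have $\mm(t,\tau(t)/2)\asymp L(t)^2/\tau(t)$. So \eqref{eq:F1} and \eqref{eq:F2} follow from parts (a) and (b) of Lemma~\ref{lem:harnack}. The bound \eqref{eq:F4} follows from \eqref{eq:F2} at $t=\pm t_j$ and from \eqref{eq:lip}.

For \eqref{eq:F3}, by Lemma~\ref{lem:harnack}(a) with $\theta=t_j/4$, it suffices to prove
\begin{equation}\label{eq:Mj}
\int_{|t|\leq\frac74t_j}c_0^2\,dt\les M_j .
\end{equation}
Let $\frac34t_j\leq t\leq\frac74t_j$ and $\zeta=w_j+|t-t_j|$. Then $\tau\asymp\zeta$, and so $|S(t)-S(t_j)|\les\log(\zeta/w_j)$. Since $S\asymp j^2$ here, we get $L(t)\leq L_j(\zeta/w_j)^{1/4}$ for large $j$. For bounded $j$ this holds up to a constant. Hence the integral of $c_0^2\asymp L^2/\tau^2$ over this interval is $O(M_j)$. The integral over $[0,\frac34t_N]$ is $O(L_N^2/t_N)=O(M_N)$. Summing over the cells of index at least $j$ and using \eqref{eq:gap}, we obtain \eqref{eq:Mj}.
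\end{proof}

\subsection{Convergence to the affine profile}

For $K\geq4$, we say that $(R,t)$ belongs to the good set $\cG_K$ if, for some cell with index $j$ and center $t_*$,
\begin{equation}\label{eq:good}
R\geq KL(t),\qquad K\beta_j(R)\leq|t-t_*|\leq t_j/K .
\end{equation}

\begin{lemma}\label{lem:good}
For every $\eta>0$ there is $K(\eta)$, independent of $N$, such that on $\cG_K$ with $K\geq K(\eta)$,
\[
E\leq\eta,\qquad f\geq(\bar f-\eta)\,|t-t_*| .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. Compactness.}
Suppose that the claim fails along a sequence with $K\to\infty$, where $N,j,R,t$ may vary. Let $\theta=|t-t_*|$ and $\sigma=\operatorname{sign}(t-t_*)$. Consider the rescaled solutions
\[
(\hat c,\hat u)(\hat R,\hat t)=\frac\theta R\,(c,\sigma u)\big(R\hat R,\ t_*+\sigma\theta\hat t\big).
\]
Fix a compact set of $(\hat R,\hat t)\in(0,\infty)^2$ and let $t'=t_*+\sigma\theta\hat t$. For $K$ large, \eqref{eq:good} shows that $t'$ lies in the same cell as $t$, that $\beta_j(R\hat R)\leq\theta\hat t$, and that $\tau(t')\asymp\theta\hat t$. Also $|S(t')-S(t)|\les|\log\hat t\,|$, so $R\hat R\geq L(t')$ for $K$ large. Now \eqref{eq:F1} and \eqref{eq:F4} give
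\begin{equation}\label{eq:two}
\hat c\asymp\hat R/\hat t ,
\end{equation}
with constants that do not depend on the compact set.

By \eqref{eq:lip}, a subsequence converges locally uniformly to a weak solution of \eqref{eq:radial} on $(0,\infty)^2$. We drop the hats. The limit satisfies \eqref{eq:two} and $|m|\leq1/\nu$, and $W/R$ and $Z/R$ are nonincreasing in $R$. It suffices to show that the limit is the affine solution \eqref{eq:affine}, since evaluation at $(1,1)$ then gives a contradiction.

\medskip
\textbf{Step 2. Rigidity.}
By monotonicity and \eqref{eq:two}, the solutions $\mu^{-1}(c,u)(\mu R,t)$ converge pointwise as $\mu\to0$, and also as $\mu\to\infty$. Each of the two limits has the form $R\,(c_*(t),u_*(t))$, with $c_*\asymp1/t$. By dominated convergence it solves \eqref{eq:radial}, which means
\[
c_*'+(1+\al d)\,u_*c_*=0,\qquad u_*'+u_*^2+c_*^2/\al=0 .
\]
The ratio $m_*=\al u_*/c_*\in[-1/\nu,1/\nu]$ then satisfies
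\[
m_*'=-c_*(1-dm_*^2),\qquad (1/c_*)'=(1+\al d)\,m_*/\al .
\]
Suppose that $m_*<1/\nu$ at some time. Since $\int_1^\infty c_*\,dt=\infty$, we get $m_*\to-1/\nu$ as $t\to\infty$. Then $1/c_*$ is eventually decreasing, which contradicts $1/c_*\asymp t$. So $m_*\equiv1/\nu$ and $(1/c_*)'=\bar f$. Using $1/c_*\asymp t$ as $t\to0$, we find $1/c_*=\bar ft$.

Thus both limits equal \eqref{eq:affine}. The monotone functions $W/R$ and $Z/R$ have equal limits at $R=0$ and $R=\infty$. They are therefore independent of $R$, and the solution is \eqref{eq:affine}.
\end{proof}

\subsection{Estimate of the characteristics}

\begin{proposition}\label{prop:bad}
For every sufficiently large $K$ there is $B(K)$ with the following property. For each $\Lambda>0$ there is $R_0=R_0(K,\Lambda)>0$ such that, for all $N$, every characteristic segment of length $\Lambda$ in $\{\delta_0L(t)\leq R\leq R_0\}$ spends a total length of at most $B(K)$ outside $\cG_K$.
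\end{proposition}

The point is that $B(K)$ does not depend on $\Lambda$.

\begin{proof}
Along a characteristic, $t$ is strictly monotone, and by \eqref{eq:mach}
\begin{equation}\label{eq:speed}
\frac{f}{1+\frac1{\al\nu}}\leq\Big|\frac{dt}{dy}\Big|\leq2f .
\end{equation}
On the segment we have $L(t)\leq R_0/\delta_0$. By taking $R_0$ small, we may therefore assume that $S(t)$ is as large as we wish, and that $t$ stays in cells of large index.

\medskip
\textbf{Step 1. Leaving the axis.}
By \eqref{eq:Lslow}, \eqref{eq:F2} and \eqref{eq:speed},
\[
\frac d{dy}\log\frac R{L(t)}\geq1-CS^{-1/4}\Big(1+\frac{R^2}{L^2}\Big).
\]
For $R_0$ small, the right side is at least $\frac12$ wherever $R\leq2KL(t)$. So after an initial piece of length at most $2\log(K/\delta_0)$, we have $R\geq KL(t)$ on the rest of the segment. We discard this initial piece.

\medskip
\textbf{Step 2. One cell.}
Fix a cell with index $j$ and center $t_*$. We show that the segment spends a length $O_K(1)$ in this cell outside $\cG_K$. By \eqref{eq:F1}, \eqref{eq:F3} and \eqref{eq:cell},
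\begin{equation}\label{eq:flow}
f\gtr|t-t_*|+\min\{t_j,\beta_j(R)\}\qquad\text{in the cell}.
\end{equation}
Where $|t-t_*|\geq t_j/K$ or $\beta_j\geq t_j/K^2$, this gives $|dt/dy|\gtr t_j/K^2$. The cell has size $O(t_j)$, so these points contribute a length $O(K^2)$. The remaining points outside $\cG_K$ lie in the bounce
\begin{equation}\label{eq:bounce}
\beta_j(R)<t_j/K^2,\qquad |t-t_*|\leq K\beta_j(R).
\end{equation}

We fix some constants that do not depend on $K$. By \eqref{eq:rstar}, choose $\eta_0>0$ such that
\[
r_0:=\frac{\bar f-\eta_0}{1+\frac1{\al\nu}}>2,
\]
and let $K_0=K(\eta_0)$ be given by Lemma~\ref{lem:good}. By \eqref{eq:flow}, choose $z_0>0$ such that $|dt/dy|\geq4z_0\beta_j$ in \eqref{eq:bounce}. Choose $\mu\in(0,1)$ with $2\mu^2K_0\leq z_0$. We assume $K\geq K_0/\mu$.

Consider first the points of \eqref{eq:bounce} with $R<L_j/\mu$. There $|t-t_*|\les_Kw_j$, so $L(t)\gtr_KL_j$ by \eqref{eq:Lslow}. Since $R\geq L(t)$, we get $R\asymp_KL_j$. These points contribute a length $O_K(1)$.

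Next consider the interval of $y$ on which $R\geq L_j/\mu$ and $\beta_j(R)<t_j/K^2$. Let $z=\pm(t-t_*)/\beta_j(R)$, with the sign chosen so that $\pm t$ increases along the segment. Since $0\leq\pa_y\log\beta_j\leq2$,
\[
\frac{dz}{dy}\geq\frac1{\beta_j}\Big|\frac{dt}{dy}\Big|-2\max\{z,0\}.
\]
If $|z|\leq K$ and $z\leq z_0$, this gives $dz/dy\geq2z_0$. Suppose instead that $z_0\leq z\leq K$. From $R\geq L_j/\mu$ we get $\beta_j(\mu R)\leq2\mu^2\beta_j(R)$, and so
\[
K_0\beta_j(\mu R)\leq|t-t_*|\leq t_j/K_0,\qquad \mu R\geq K_0L(t).
\]
That is, $(\mu R,t)\in\cG_{K_0}$. Since $f$ is nondecreasing in $R$, Lemma~\ref{lem:good} gives
\[
f(R,t)\geq f(\mu R,t)\geq(\bar f-\eta_0)|t-t_*| .
\]
By \eqref{eq:speed}, $dz/dy\geq(r_0-2)z\geq(r_0-2)z_0$.

In both cases $dz/dy\gtr1$. Hence $z$ crosses $[-K,K]$ at most once on this interval, and it does so in length $O(K)$.

\medskip
\textbf{Step 3. Counting the cells.}
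Let $R_-$ and $R_+\leq e^\Lambda R_-$ be the radii at the two ends of the segment. Let $J\geq1$ be the least integer with $M_Jt_J\leq R_-^2$.

If $J\leq N$, the cells of index at least $J$ fill $\{|t|\leq\frac32t_J\}$. There $f\gtr t_J$ by \eqref{eq:F3}. So the segment spends a length $O(1)$ in all of these cells together.

Let $j\leq J-2$ be the index of a cell that the segment meets. Then $R_-^2<M_{j+1}t_{j+1}$, and so
\[
\frac{\beta_j(R_+)}{t_j}\leq2^{-j}+e^{2\Lambda}\,\frac{M_{j+1}}{M_j}.
\]
By \eqref{eq:gap}, the right side is as small as we wish if $R_0$ is small, because $j$ is then large. By \eqref{eq:F4} and \eqref{eq:speed}, passing between $|t|=t_j$ and $|t|=\frac32t_j$ requires a length of at least $C^{-1}\log(t_j/\beta_j(R_+))$. This exceeds $\Lambda$ if $R_0$ is small. So the segment crosses no such cell completely. Since $t$ is monotone, it meets the interior of at most two of them.

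There are at most two cells of index $J-1$. Thus Step 2 is needed for at most four cells, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{Step 1. Uniform estimates.}
Fix $R_1\geq1$ and $\eta>0$. Choose $K\geq K(\eta/2)$ large, and apply Proposition~\ref{prop:bad} with $\Lambda_0=2B(K)/\eta$. Since $E\leq1$ everywhere and $E\leq\eta/2$ on $\cG_K$, we have $\int E\,dy\leq\eta\Lambda_0$ on each segment of length $\Lambda_0$ in $\{R\leq R_0\}\setminus\cU$. Any segment in $\{R\leq R_1\}\setminus\cU$ consists of such pieces and of a remainder of length at most $\Lambda_0+|\log(R_1/R_0)|$. So \eqref{eq:average} holds uniformly in $N$. By Proposition~\ref{prop:higher}, so does \eqref{eq:allder}.

By \eqref{eq:cell}, on a cell of index $j$,
\begin{equation}\label{eq:c0}
\exp(-Cj^{3/2})\les c_0\les4^j\exp(-C^{-1}j^{3/2}).
\end{equation}
In particular $c_0\les1$, and Lemma~\ref{lem:harnack}(a) with $\theta=R$ gives $c\les1$. The bound \eqref{eq:F4} with $j=1$ gives a positive lower bound for $c$ on compact subsets of $\{R>0\}$.

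\medskip
\textbf{Step 2. The limit.}
As $N\to\infty$ we have $\e\to0$. By Step 1, a subsequence converges in $C^\infty_{\rm loc}(\{R>0\})$ to a solution of \eqref{eq:radial} with $c>0$, which we again denote by $(c,u)$. From now on $\tau$ and $L$ are the functions \eqref{eq:tau} with $N=\infty$. For $t\neq0$ the limit satisfies \eqref{eq:axis} in $0<R\leq\delta_0L(t)$. By Lemma~\ref{lem:smooth}, it defines a smooth solution of \eqref{eq:euler} with $\rho>0$ on $(\R^d\times\R)\setminus\{(0,0)\}$. Moreover $c(0,t)\asymp L(t)/\tau(t)$. Since $j\asymp|\log|t||$ on a cell of index $j$, the bounds \eqref{eq:c0} give \eqref{eq:rate}, with the singular time at $0$.

We check continuity at $(0,0)$. Given $\eta>0$, by \eqref{eq:c0} there is $j$ such that $c_0\leq\eta$ on $[-t_j,t_j]$ for all $N\geq j$. If $|t|+R/\eta\leq t_j$, then Lemma~\ref{lem:harnack}(a) with $\theta=R/\eta$ gives $c\les\eta$. Since $|u|\leq c/2$, the solution extends continuously to $(0,0)$ with $\rho=0$ and $\uu=0$.

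\medskip
\textbf{Step 3. Sobolev bounds.}
Let $R\leq\frac12$, and let $j\geq1$ be the least integer with $M_jt_j\leq R^2$. By \eqref{eq:cell}, $j\les|\log R|^{2/3}$. We claim that
\[
|u|+|\pa_y^i(c,u)|\les R/w_j\qquad\text{for all }t\text{ and all }i\geq1 .
\]
If $|t|\leq\frac32t_j$, then $f\gtr t_j\geq w_j$ by \eqref{eq:F3}, and the claim follows from \eqref{eq:allder}. Otherwise $\tau(t)\gtr w_j$. We then use \eqref{eq:F1} and \eqref{eq:allder} if $R\geq\delta_0L(t)$, and \eqref{eq:axis} if $R\leq\delta_0L(t)$. This proves the claim. It implies
\[
|\nabla^k(c,\uu)(x,t)|\les|x|^{1-k}\exp\big(C\big|\log|x|\big|^{2/3}\big),\qquad k\geq1,\quad 0<|x|\leq\tfrac12 .
\]
Decompose $(c,\uu)(x,t)-(c,\uu)(0,t)$ into smooth pieces supported in $|x|\asymp2^{-i}$. For any $\eta>0$ and $s\geq0$, the $i$-th piece has $H^s$ norm at most $C_{s,\eta}2^{-i(d/2+1-\eta-s)}$. This is immediate for integer $s$ and follows by interpolation in general. Summing over $i$, we see that $(c,\uu)$ is bounded in $H^s$ near the origin, uniformly in $t$, for every $s<\frac d2+1$.

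\medskip
\textbf{Step 4. Localization.}
Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $1\leq|x|\leq3$ and supported in $\frac12\leq|x|\leq4$. For $T\in(0,1]$, consider the data
\[
\chi\,(c,\uu)(\cdot,-T)+(1-\chi)\,(1,0)\qquad\text{at time }t=-T .
\]
They are bounded in every $C^k$, and their sound speed is bounded below, uniformly in $T$. So for $T$ small they launch a smooth solution with positive density on $[-T,T]$, whose propagation speed is bounded uniformly in $T$. By finite speed of propagation, for $T$ small this solution agrees with $(c,\uu)$ near $|x|=2$, and it equals $(1,0)$ for $|x|\geq5$.

We use $(c,\uu)$ in $|x|\leq2$ and the new solution in $|x|\geq2$, and shift time by $T$. The resulting solution has all the properties stated in Theorem~\ref{thm:main}. \qed

\appendix

\section{Proof of Lemma \ref{lem:system}}\label{app:identities}

Time reversal exchanges $W$ with $Z$, $m$ with $-m$, and $D_+$ with $D_-$. So it suffices to treat the upper sign. Let $\mathcal D=(1+\frac m\al)D_+=\frac{\lam_+}{c}D_+$. The second equation in \eqref{eq:WZ} gives $R\pa_tZ=\lam_-\pa_yZ-nc^2m$. Together with the first, this yields
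\begin{equation}\label{eq:DW}
\frac{\mathcal DW}{W}=-\frac{nm}{1+m},\qquad \frac{\mathcal DZ}{Z}=2(1-\kp_-)-\frac{nm}{1-m}.
\end{equation}
Since $W/Z=(1+m)/(1-m)$, we obtain
\[
\mathcal Dm=\frac{1-m^2}{2}\Big(\frac{\mathcal DW}{W}-\frac{\mathcal DZ}{Z}\Big)=nm^2-(1-m^2)(1-\kp_-),
\]
which is \eqref{eq:m}.

Next, write the first equation in \eqref{eq:WZ} as
\[
\lam_+\pa_yW+R\pa_tW=-\frac n4(W^2-Z^2).
\]
Applying $\pa_y$ and using the equation to eliminate $R\pa_tW$, we get
\[
\lam_+D_+\pa_yW=(\lam_+-\pa_y\lam_+)\,\pa_yW+\frac n4(W^2-Z^2)-\frac n2\big(W\pa_yW-Z\pa_yZ\big).
\]
We subtract this from the equation for $W$. Since $\lam_+-\pa_y\lam_+=aW\kp_++bZ\kp_-$, the result is
\[
\lam_+D_+(\kp_+W)=-\frac n2\big(W^2\kp_+-Z^2\kp_-\big)-(aW\kp_++bZ\kp_-)(1-\kp_+)W .
\]
Dividing by $cW$ and using \eqref{eq:DW}, we arrive at
\[
\mathcal D\kp_+=\Big(\frac{nm}{1+m}-\frac{n(1+m)}2\Big)\kp_++\frac{n(1-m)^2}{2(1+m)}\kp_--(1-\kp_+)\big(a(1+m)\kp_++b(1-m)\kp_-\big),
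\]
which is \eqref{eq:k}. \qed

\section{Proof of Lemma \ref{lem:smooth}}\label{app:axis}

Let $q=R^2$ and $v=\rho u/R$, and regard all functions as functions of $(q,t)$. Since $R^n\rho u\to0$ as $R\to0$, the mass equation gives
\begin{equation}\label{eq:v}
v(q,t)=-\int_0^1z^n\,(\pa_t\rho)(z^2q,t)\,dz,\qquad 2q\,\pa_qv=-d\,v-\pa_t\rho .
\end{equation}
The momentum equation reads $2\pa_q\cB=-\pa_t(v/\rho)$, where $\cB=c^2/(2\al)+qv^2/(2\rho^2)$. Expanding $\pa_q\cB$ and using \eqref{eq:v}, we find for $q>0$
\begin{equation}\label{eq:rhoq}
\Big(c^2-\frac{qv^2}{\rho^2}\Big)\frac{\pa_q\rho}{\rho}=\frac{nv^2+v\,\pa_t\rho}{2\rho^2}-\frac12\,\pa_t\Big(\frac v\rho\Big).
\end{equation}
The first factor equals $c^2-u^2$, so it is bounded below.

Let $\mathcal C^k$ be the class of functions $F$ such that $\pa_q^i\pa_t^lF$ is continuous up to $q=0$ for all $i\leq k$ and $l\geq0$. By assumption, $\rho\in\mathcal C^0$. If $\rho\in\mathcal C^k$, then $v\in\mathcal C^k$ by \eqref{eq:v}, and hence $\rho\in\mathcal C^{k+1}$ by \eqref{eq:rhoq}. Thus $\rho$ and $v$ are smooth functions of $(|x|^2,t)$ up to $x=0$. So $\rho$ and $\uu=xv/\rho$ are smooth, and they solve \eqref{eq:euler} on the axis by continuity. \qed

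\end{document}
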